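\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{obs}[thm]{Observation}

\newcommand{\trel}{T_{\mathrm{rel}}}
\newcommand{\te}{T_{\mathrm{East}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\Sin}{S_{\mathrm{in}}}
\newcommand{\Sout}{S_{\mathrm{out}}}
\DeclareMathOperator{\Var}{Var}

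\begin{document}
\title{Tracer diffusion in KCM:\\ a fractional Stokes--Einstein relation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kinetically constrained models (KCM) are reversible spin dynamics on $\Z^d$ used to describe liquids near the glass transition. In fragile liquids the relaxation time $\tau$ diverges in a super-Arrhenius way, and the diffusion coefficient behaves like $D\approx\tau^{-\xi}$ with $\xi<1$. Simulations suggested the same for a tracer in the East model, but Blondel and Toninelli showed that $\xi=1$ in one dimension. Their work leaves open whether any KCM with super-Arrhenius relaxation has a fractional exponent.

We show that such KCM exist. For every $\varepsilon>0$ we give a two-dimensional update family with $\tau=\exp(\Theta((\log q)^2))$ and $\tau^{-3/4-\varepsilon}\le D\le\tau^{-3/4+\varepsilon}$ as the density $q$ of empty sites vanishes. By contrast, we prove that $\xi=1$ for the East model in every dimension. We also determine the critical exponent of $D$ for all two-dimensional critical KCM with infinitely many stable directions. The main tool is a version of the energy barrier for droplets of Hartarsky, Mar\^ech\'e and Toninelli which remains effective far beyond the typical distance between droplets.
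\end{abstract}

\section{Introduction}

A kinetically constrained model (KCM) is a Markov process in which every site of $\Z^d$ is empty or occupied. A site is resampled at rate one, becoming empty with probability $q$, provided that a suitable set of nearby sites is empty. The suitable sets form the \emph{update family} $\cU$. These models go back to Fredrickson and Andersen~\cite{FA}, and the limit $q\to0$ corresponds to cooling a liquid towards its glass transition. We refer to \cite{HT} for the mathematical theory. A KCM is called \emph{fragile}, or super-Arrhenius, if its relaxation time $\tau$ grows faster than every power of $1/q$.

One of the main experimental features of fragile liquids is that diffusion decouples from relaxation. The Stokes--Einstein relation predicts that the diffusion coefficient $D$ is of order $1/\tau$. What is observed instead is a \emph{fractional} relation $D\approx\tau^{-\xi}$ with $\xi<1$, for instance $\xi\approx0.77$ in \cite{Swallen}. To see whether KCM account for this, Jung, Garrahan and Chandler~\cite{JGC} added a \emph{tracer}, a random walk which may only jump between empty sites. For the one-dimensional East model, the simplest fragile KCM, their simulations gave $\xi\approx0.73$. Fractional exponents were later reported for East models in higher dimensions as well \cite{BCG,Kim}.

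The rigorous study of the tracer is due to Blondel~\cite{Blondel} and Blondel and Toninelli~\cite{BT}. They proved that it is diffusive whenever the relaxation time is finite, with
\begin{equation}\label{eq:apriori}
cq^2/\tau\le D\le q^2,
\end{equation}
and they found the order of $D$ for a class of non-cooperative models, whose time scales are polynomial. For the one-dimensional East model they showed that the lower bound in \eqref{eq:apriori} is correct up to a power of $q$. Hence $\xi=1$ there, contrary to the numerical prediction. This leaves three questions. Does a fractional exponent appear for the East model when $d\ge2$? Does it appear for any fragile KCM at all? And how does $D$ scale in the other universality classes? To our knowledge, nothing beyond \eqref{eq:apriori} has been proved for a fragile KCM in dimension at least two.

Much more is known about $\tau$. Its sharp logarithmic asymptotics for the East model in any dimension were found by Chleboun, Faggionato and Martinelli~\cite{CFM16}. In two dimensions there is a complete universality theory (see \cite{HT}). In particular, Hartarsky, Mar\^ech\'e and Toninelli~\cite{HMT}, matching an upper bound of Martinelli, Morris and Toninelli~\cite{MMT}, proved that $\tau=\exp(q^{-2\alpha+o(1)})$ for critical families of difficulty $\alpha$ with infinitely many stable directions. The key idea of \cite{HMT} is to read \emph{droplets} off the bootstrap percolation closure of the configuration in slabs, rather than off the configuration itself. Droplets defined in this way are insensitive to most updates and move like the empty sites of the East model. Moving one over a long distance therefore requires logarithmically many of them at once.

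In this work we use that idea to address the three questions. Our main result, Theorem~\ref{th:main}, gives fragile KCM on $\Z^2$ with a fractional relation, the exponent being arbitrarily close to $3/4$. Theorem~\ref{th:east} shows that the East model has $\xi=1$ in every dimension. Theorem~\ref{th:univ} gives the scaling of $D$ in the supercritical rooted class and in the class studied in \cite{HMT}.

The reason behind Theorem~\ref{th:main} is that the tracer moves as soon as the regions accessible to the droplets \emph{percolate}, whereas relaxation requires them to \emph{cover} the plane. If these regions are thin and have two different orientations, the first happens long before the second. The difficulty is to prove that they stay thin. The barriers of \cite{HMT,HM,Mareche,CFM16} start from a region with no droplets, and such a region is never larger than the scale at which percolation sets in. We need a barrier in a region containing polynomially many droplets, which can cooperate, and we need it with an almost sharp constant.

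Section~\ref{sec:models} contains the definitions and the results, and Section~\ref{sec:sketch} an outline of the argument. The update families of Theorem~\ref{th:main} are described geometrically in Section~\ref{sec:prelim}. Section~\ref{sec:barrier}, the heart of the paper, establishes their energy barrier. In Section~\ref{sec:tracer} we pass from barriers to the tracer and prove the three theorems. Section~\ref{sec:open} lists open problems.

\section{Models and background}\label{sec:models}

\subsection{Bootstrap percolation}

An \emph{update family} $\cU$ is a finite collection of finite nonempty subsets of $\Z^d\setminus\{0\}$, called \emph{rules}. The \emph{closure} $[A]$ of $A\subset\Z^d$ is the smallest set containing $A$ which contains $x$ whenever it contains $x+U$ for some $U\in\cU$.

Let $d=2$. A unit vector $u$ is \emph{unstable} if some rule lies in $\{x:\langle x,u\rangle<0\}$, and \emph{stable} otherwise. Following \cite{BSU}, $\cU$ is \emph{supercritical} if some open semicircle contains no stable direction. It is \emph{critical} if it is not supercritical and some open semicircle contains finitely many stable directions. A supercritical family is \emph{rooted} if it has two distinct stable directions that are not opposite \cite{MMT}. A critical family has a \emph{difficulty} $\alpha\in\{1,2,\dots\}$, see \cite{BDMS} or \cite[Definition~2.2]{HMT}. We use $\alpha$ only through the results of \cite{HMT,MMT}.

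\subsection{Kinetically constrained models}

We identify a configuration with its set $\omega\subset\Z^d$ of empty sites, and call an event \emph{increasing} if it is preserved by enlarging $\omega$. Under the measure $\mu$ each site is empty with probability $q$, independently. Throughout,
\[\theta=\log_2(1/q).\]
We write $\omega^x$ for $\omega$ with the state of $x$ flipped, and $\sigma_x\omega=\omega-x$. The mean and variance over the sites of $V$, with the other sites fixed, are denoted by $\mu_V$ and $\Var_V$. Let $c_x$ be the indicator that $x+U\subset\omega$ for some $U\in\cU$. The KCM resamples $x$ at rate $c_x$. It is reversible for $\mu$, with Dirichlet form
\[\cD(f)=\sum_x\mu(c_x\Var_x f)=q(1-q)\sum_x\mu\big(c_x\,(f(\omega^x)-f(\omega))^2\big).\]
The \emph{relaxation time} $\trel\ge1$ is the best constant such that $\Var_\mu f\le\trel\cD(f)$ for all local $f$. The \emph{infection time} $\tau_0$ is the first time the origin is empty in the stationary process. One has (see \cite[Theorem~4.4]{CMRT} and \cite[Section~2.2]{MMT})
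\begin{equation}\label{eq:tautrel}
q\,\E(\tau_0)\le\trel .
\end{equation}

\begin{defn}[Legal path]
A sequence $(\omega_0,\dots,\omega_T)$ of configurations is a \emph{legal path} if, for each $t\ge1$, either $\omega_t=\omega_{t-1}$, or $\omega_t=\omega_{t-1}^x$ for a site $x$ with $c_x(\omega_{t-1})=1$.
\end{defn}

The translated rule which allows a flip is empty both before and after it. In particular, the reverse of a legal path is legal.

\paragraph{The East model}
The East model on $\Z^d$ has the rules $\{-e_1\},\dots,\{-e_d\}$. By \cite[Theorem~1]{CFM16},
\begin{equation}\label{eq:eastd}
\log_2\trel=(1+o(1))\,\theta^2/(2d).
\end{equation}
Let $\te(\ell,p)$ be the relaxation time of the East model on $\{1,\dots,\ell\}$ with density $p$ of empty sites and site $0$ kept empty. We let $\ell=\infty$ stand for the model on $\Z$. Put $\theta_p=\log_2(1/p)$. By \cite[Theorem~2]{CFM14} (restated in \cite[Theorem~2]{CFM16}), as $p\to0$,
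\begin{equation}\label{eq:east1}
\log_2\te(\ell,p)\le n\theta_p-n^2/2+O(\theta_p\log\theta_p)\qquad\text{if }\ell\le2^n\le 1/p.
\end{equation}
In the \emph{block} East model each site is replaced by $k$ spins, which are resampled together when the previous block is entirely empty. Its relaxation time is at most $q^{-k}\te(\ell,q^k)$, see \cite[Section~3.3]{CFM16} and \cite[Section~3]{MMT}.

\subsection{The tracer}

Run the stationary KCM and start a walk $X_t$ at the origin. It jumps to each nearest neighbour at rate one, provided that both its position and that neighbour are empty. It does not affect the KCM. If $\trel<\infty$, then $X$ converges under diffusive scaling to a Brownian motion \cite{Blondel}. The \emph{diffusion coefficient} $D$ is the trace of the limiting covariance matrix divided by $2d$. It satisfies the variational formula \cite{Spohn,Blondel}
\begin{equation}\label{eq:var}
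D=\frac1d\sum_{i=1}^d\inf_{f\text{ local}}\cF_i(f),\qquad
\cF_i(f)=\cD(f)+\frac12\sum_{\|e\|_1=1}\mu\Big(\1_{\{0,e\in\omega\}}\big(\langle e,e_i\rangle+f(\sigma_e\omega)-f(\omega)\big)^2\Big).
\end{equation}

If $V$ contains $0$ and a neighbour $e$ of $0$, then every local $g$ satisfies
\begin{equation}\label{eq:pin}
q^2\mu_V(g)^2\le2\mu_V\big(\1_{\{0,e\in\omega\}}g^2\big)+2\Var_Vg .
\end{equation}
Indeed, write $\mu_V(g)=g-(g-\mu_V(g))$, square, and integrate over the event $\{0,e\in\omega\}$. For $V=\Z^d$ and $g=1+f\circ\sigma_{e_1}-f$ this gives $q^2\le(4+8\trel)\cF_1(f)$. We recover Blondel's lower bound in the form
\begin{equation}\label{eq:lower}
D\ge q^2/(12d\,\trel).
\end{equation}

\subsection{Results}

For $k\ge2$ define two subsets of the antidiagonal of $\Z^2$, each with $k$ elements,
\[P_1=\{(2^j,-2^j):1\le j\le k\},\qquad P_2=\{(2^j,-2^j):k<j\le2k\},\]
and the update family
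\[\cU_k=\{P_i-x-e_i:\ i\in\{1,2\},\ x\in P_i\}.\]
In words, an empty translate of $P_i$ allows each site of its shift by $e_i$ to be updated. Every $u$ with $\langle u,e_1\rangle>0$ is unstable, as one sees by taking $x\in P_1$ with $\langle x,u\rangle$ maximal. Every $u$ with both coordinates nonpositive is stable, since each rule contains $-e_1$ or $-e_2$. So $\cU_k$ is supercritical rooted.

In the following statements $\tau$ stands for either $\trel$ or $\E(\tau_0)$.

\begin{thm}\label{th:main}
For every $\varepsilon>0$ and every $k\ge k_0(\varepsilon)$, the KCM with update family $\cU_k$ satisfies, for all sufficiently small $q$,
\[\left|\frac{\log_2\tau}{k^2\theta^2}-\frac12\right|\le\varepsilon,\qquad
\left|\frac{\log_2(1/D)}{k^2\theta^2}-\frac38\right|\le\varepsilon,\qquad
\tau^{-3/4-\varepsilon}\le D\le\tau^{-3/4+\varepsilon}.\]
\end{thm}

Thus, for one fixed update family, the ratio $\log(1/D)/\log\tau$ stays bounded away from $0$ and $1$. We do not prove that it converges; see Conjecture~\ref{conj}.

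The next result shows that the fractional exponents seen in simulations of the East model are not asymptotic in any dimension. The case $d=1$ is due to \cite{Blondel,BT}.

\begin{thm}\label{th:east}
For the East model on $\Z^d$, $d\ge1$, we have $D=2^{-(1+o(1))\theta^2/(2d)}=\tau^{-1+o(1)}$ as $q\to0$.
\end{thm}

Finally, energy barriers slow the tracer down in two whole universality classes.

\begin{thm}\label{th:univ}
Let $\cU$ be a two-dimensional update family and let $q\to0$.
\begin{enumerate}[label=(\alph*)]
\item If $\cU$ is supercritical rooted, then $D=\exp(-\Theta((\log q)^2))$.
\item If $\cU$ is critical with difficulty $\alpha$ and infinitely many stable directions, then $D=\exp(-q^{-2\alpha}|\log q|^{O(1)})$.
\end{enumerate}
\end{thm}

\section{Sketch of the proof}\label{sec:sketch}

This section is heuristic. For $\cU_k$, a droplet is an empty translate of $P_1$ or $P_2$, and droplets have density $p=q^k$. A droplet of the first type drives an East model along a horizontal lane, and one of the second type along a vertical lane. By \eqref{eq:east1}, it reaches distance $p^{-a}$ in time about $2^{(a-a^2/2)k^2\theta^2}$, for $a\le1$. So at that time the active region is a union of horizontal and vertical sticks of length $p^{-a}$. These percolate at $a=1/2$ and cover the plane at $a=1$, which gives the constants $3/8$ and $1/2$.

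Comparison with the East model turns this picture into a lower bound on $D$ and an upper bound on $\tau$. For the converse bounds we must take into account that lanes are not independent. Each site lies in $2k$ lanes, so a droplet can be assembled one site at a time by waves arriving along other lanes. Droplets can therefore change lane and direction. If this were cheap, they would have the entropy of the two-dimensional East model, and $\tau$ would be about $2^{k^2\theta^2/4}$.

As in \cite{HMT}, we work with the closure of the configuration in slabs. We bound the cost of bringing a droplet through a slab by repeated halving, as is done for the East model in \cite{SE,CDG} and for general families in \cite{Mareche,HM}. Each halving should produce one more droplet, and its position should be confined to a single lane. There are two cases.
\begin{itemize}
\item Suppose that few neighbouring lanes are ever active at the same time. Then a droplet receives only a few of its sites from other lanes at any moment, so it is almost complete for a long time before it appears. We show that an almost complete droplet is present in the given lane throughout some crossing of half the depth.
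\item Suppose that many neighbouring lanes are active at some time. We trace this crowd upstream and find a crossing of a thin slab during which a crowd is always present in another slab. A crowd is so unlikely that it pays both for the lost depth and for the unknown position.
\end{itemize}
Counting almost complete droplets in place of complete ones is the source of the error $\varepsilon$.

To bound $D$ from above, we use a barrier to define a set of sites which contains all empty sites, changes very rarely and does not percolate. The tracer is trapped in a component of this set, and the position of that component provides a test function for \eqref{eq:var}. This step works for every update family, and it also gives Theorems~\ref{th:east} and~\ref{th:univ}.

\section{Preliminaries and notation}\label{sec:prelim}

In this section and the next one the update family is $\cU_k$.

\paragraph{Constants}
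Fix $\delta\in(0,1/10)$. Choose positive integers $r$, $M$ and $k$, in this order, so large that
\begin{equation}\label{eq:constants}
\frac1{\log_2\gamma}\ge1-\frac\delta2\ \text{ for }\gamma=2+2^{1-r},\qquad
\frac{\delta M}2\ge r+4,\qquad 7M\le\frac{\delta k}4 .
\end{equation}
Set $\rho=q^{k-7M}$, so that $q^{-(1-\delta)k}\le\rho^{-(1-\delta/2)}$. The letters $c,C$ denote positive constants which may depend on these parameters, but not on $q$, and may change from line to line. We always assume that $q$ is small enough.

\paragraph{Cells and lanes}
The \emph{height} of $x\in\Z^2$ is $x_1+x_2$. A \emph{cell of type $i$} is a translate $Z$ of $P_i$. All its sites have the same height, and its \emph{successor} $Z^+=Z+e_i$ lies one level higher. Each site belongs to exactly $2k$ cells. A site $x$ may be flipped if and only if $x\in Y^+$ for some empty cell $Y$.

The \emph{lane} of $Z=P_i+x$ is the set of cells $\{Z+je_i:j\in\Z\}$. It has one cell at each height and is determined by its type $i$ and its \emph{index} $x_{3-i}$. A site lies in a lane if it lies in one of its cells. A \emph{bundle} is a set of $2^{2k+1}$ lanes of the same type with consecutive indices. A set of lanes is \emph{$m$-sparse} if it has at most $m$ elements in each bundle.

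\begin{obs}\label{obs:sparse}
Two distinct cells share at most one site. If $\cL$ is an $m$-sparse set of lanes and $Z$ is a cell, then at most $2m$ sites of $Z$ lie in lanes of $\cL$ other than the lane of $Z$.
\end{obs}
\begin{proof}
The numbers $2^j-2^{j'}$ with $j\ne j'$ are all different, so two sites determine at most one cell. Hence every lane other than that of $Z$ contains at most one site of $Z$. The indices of the lanes of a given type which meet $Z$ differ by less than $2^{2k+1}$, so these lanes lie in one bundle.
\end{proof}

\paragraph{Slabs and cones}
A \emph{slab} is the set of sites whose height lies in a given finite interval. Let $S(Z,n)$ be the slab consisting of the level of the cell $Z$ and the $n-1$ levels below it. Given a slab $S$ and a configuration $\omega$, a cell is \emph{$S$-spanned} if it is contained in $S\cap[\omega\cap S]$. A lane is \emph{$S$-active} if it has an $S$-spanned cell.

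Call $Y$ a \emph{parent} of $Z$ if $Y^+$ meets $Z$. The \emph{cone} $K(Z)$ is the union of $Z$, its parents, their parents, and so on. A cell which allows a site of $K(Z)$ to flip is itself contained in $K(Z)$, and a parent of a cell lies within distance $C$ of it. This gives the following.

\begin{obs}\label{obs:cone}
If $(\omega_t)$ is a legal path, then so is $(\omega_t\cap K(Z))$. Whether $Z$ is $S(Z,n)$-spanned depends only on the sites of $K(Z)\cap S(Z,n)$, and these lie within distance $Cn$ of $Z$.
\end{obs}

\section{The energy barrier along a lane}\label{sec:barrier}

\subsection{Weak cells and crowds}

\begin{defn}[Weak cell, crowd]
A cell is \emph{weak} if at most $6M$ of its sites are occupied. A \emph{crowd} is a set of $M$ weak cells lying in distinct lanes of one bundle. A slab is \emph{crowded} if it contains a crowd.
\end{defn}

A given cell is weak with probability at most $C\rho$. By Observation~\ref{obs:sparse}, a crowd has at least $M(k-7M)$ empty sites. A ball of radius $Cn$ meets $O(n)$ bundles, each in $O(n)$ cells. Therefore
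\begin{equation}\label{eq:crowd}
\mu(\text{there is a crowd in a given ball of radius }Cn)=O(n^{M+1}\rho^M).
\end{equation}

In the absence of crowds, taking the closure activates no unexpected lane.

\begin{lem}[Closure]\label{lem:closure}
Let $S$ be a slab which is not crowded in $\omega$. Let $\cE$ be a set of cells on the level just below $S$ whose lanes form an $m$-sparse set, where $0\le m\le2M$. Let $\cL$ consist of these lanes and of the lanes having a weak cell in $S$. Then $\cL$ is $(m+M)$-sparse, and every cell in $S$ contained in $[(\omega\cap S)\cup\bigcup\cE]$ belongs to a lane of $\cL$.
\end{lem}
\begin{proof}
Sparsity holds because $S$ is not crowded. Suppose that the second assertion fails, and let $Z$ be a lowest cell contained in the closure whose lane is not in $\cL$. A site of $Z$ outside $\omega\cap S$ belongs either to a cell of $\cE$ or to the successor of a lower cell of the closure. In both cases it lies in a lane of $\cL$. By Observation~\ref{obs:sparse} there are at most $2(m+M)\le6M<k$ such sites. So $Z$ lies in $S$ and is weak, a contradiction.
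\end{proof}

Taking $\cE=\varnothing$, we obtain:
\begin{equation}\label{eq:active}
\text{if $S$ is not crowded, then the $S$-active lanes form an $M$-sparse set.}
\end{equation}

\subsection{Crossings}

\begin{defn}[Crossing]
A legal path $(\omega_0,\dots,\omega_T)$ is a \emph{crossing of depth $n$ to the cell $Z$} if $Z$ is not $S(Z,n)$-spanned in $\omega_0$ and $Z$ is empty in $\omega_T$. A property holds \emph{during} the crossing if it holds at all times $1,\dots,T$.

A \emph{subcrossing} is a crossing, of any depth and to any cell, obtained by following the path forwards or backwards from a time in $[0,T]$ to a time in $[1,T]$.
\end{defn}

Note that $T\ge1$ for every crossing. All times of a subcrossing, except possibly its initial one, lie in $[1,T]$.

\begin{defn}[Barrier]
A \emph{barrier} for $(Z,n)$ is an increasing event, depending only on the sites of $K(Z)\cap S(Z,n)$, which every crossing of depth $n$ to $Z$ visits at some time $t\ge1$. Fix a barrier $\cB(Z,n)$ of least probability, and set $b(n)=\max_Z\mu(\cB(Z,n))$.
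\end{defn}

The sure event is a barrier, so $b(n)\le1$. A crossing of depth $n$ is also a crossing of any smaller depth, so $b$ is nonincreasing. The goal of this section is the following estimate.

\begin{prop}\label{prop:barrier}
For fixed $a\in(0,1-\delta]$ and all sufficiently small $q$,
\[\log_2b\big(\lfloor q^{-ak}\rfloor\big)\le-\big(a-a^2/2-\delta\big)k^2\theta^2 .\]
\end{prop}

For the next two lemmas fix integers $n\ge m\ge1$ and a crossing $(\omega_0,\dots,\omega_T)$ of depth $2n+2m$ to a cell $Z$. Cut $S(Z,2n+2m)$, from top to bottom, into four slabs
\[\Sin,\quad\Sout,\quad S',\quad S''\]
with $n$, $n$, $m$ and $m$ levels respectively, and put $S=\Sin\cup\Sout$. We call the crossing \emph{quiet} if the set of $S$-active lanes is $3M$-sparse at each time $t\in[1,T]$.

\subsection{Quiet crossings}

\begin{lem}\label{lem:quiet}
A quiet crossing has a subcrossing of depth $n$ to a cell $Y$ such that one of the following holds.
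\begin{enumerate}[label=(\roman*)]
\item $Y=Z$, and during the subcrossing the lane of $Z$ has a weak cell in $\Sout$.
\item $Y$ is the top cell in $\Sout$ of the lane of $Z$, and during the subcrossing this lane has a weak cell in $\Sin$.
\item $Y$ is a parent of a cell in $\Sin$ which belongs to the lane of $Z$ and is weak during the subcrossing.
\end{enumerate}
In (i) and (ii) the weak cell may depend on time.
\end{lem}
\begin{proof}
Let $Z_1,\dots,Z_n=Z$ be the cells in $\Sin$ of the lane of $Z$, from bottom to top, and let $Z_0$ be the top cell of this lane in $\Sout$. Call a site of the lane \emph{exposed} if it lies in the successor of an $S$-spanned cell of another lane. Call a cell of the lane \emph{lit} if each of its sites is empty or exposed. The crossing is quiet, so Observation~\ref{obs:sparse} shows that
\begin{equation}\label{eq:lit}
\text{at times $t\ge1$, every lit cell is weak.}
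\end{equation}
Moreover, for $X\in\{\Sin,\Sout\}$ and at any time,
\begin{equation}\label{eq:lowest}
\text{if the lane of $Z$ is $X$-active, then it has a lit cell in $X$.}
\end{equation}
Indeed, take its lowest $X$-spanned cell. An occupied site of this cell lies in the successor of an $X$-spanned cell, which belongs to another lane by minimality.

A lit $Z_i$ is $S$-spanned, and then so is $Z$. Hence none of $Z_1,\dots,Z_n$ is lit at time $0$. Let $s$ be the last time at which none of them is lit. We have $s<T$, since $Z$ is empty at time $T$. By \eqref{eq:lowest}, $Z$ is not $\Sin$-spanned at time $s$. By \eqref{eq:lit}, the lane has a weak cell in $\Sin$ at every time in $(s,T]$. At least one of the following three cases occurs.

\smallskip\noindent\textbf{Case 1.} \emph{$Z_0$ is $\Sout$-spanned at all times in $(s,T]$.} The path from $s$ to $T$ is a subcrossing of depth $n$ to $Z$. By \eqref{eq:lowest} and \eqref{eq:lit}, it satisfies (i).

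\smallskip\noindent\textbf{Case 2.} \emph{$Z_0$ is not $\Sout$-spanned at some time in $(s,T]$, and is empty at another time in $(s,T]$.} The path from the former time to the latter is a subcrossing of depth $n$ to $Z_0$. It satisfies (ii).

\smallskip\noindent\textbf{Case 3.} \emph{$Z_0$ is not empty at any time in $(s,T]$.} Let $t_1$ be the first time in $[s,T]$ at which some $Z_i$ with $i\ge1$ is empty, and fix such an $i$. Empty cells are lit, so $t_1>s$. Let $s'\in[s,t_1)$ be the last time before $t_1$ at which $Z_i$ is not lit.

At time $s'$ some site $x\in Z_i$ is occupied and not exposed. It is emptied in a step from $t-1$ to $t$, for some $t\in(s',t_1]$. So there is a cell $Y$ with $x\in Y^+$ which is empty at times $t-1$ and $t$. We claim that $Y\ne Z_{i-1}$. For $i=1$ this is the hypothesis of the case, at time $t$. For $i\ge2$ it follows from the minimality of $t_1$, at time $t-1$.

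Thus $Y$ belongs to another lane. As $x$ is not exposed at time $s'$, the cell $Y$ is not $S$-spanned at that time. Since $S(Y,n)\subset S$, the path from $s'$ to $t$ is a subcrossing of depth $n$ to $Y$. During it $Z_i$ is lit, hence weak, and (iii) holds.
\end{proof}

\subsection{Crossings which are not quiet}

\begin{lem}\label{lem:loud}
Suppose that the crossing is not quiet. Then it has a subcrossing of depth $m$, to a cell on the top level of $S'$ or of $S''$, during which another one of the three slabs $S,S',S''$ is crowded.
\end{lem}
\begin{proof}
Assume that there is no such subcrossing. Let $(X,X^-)$ be either $(S,S')$ or $(S',S'')$. Let $I$ be a nonempty interval of times in $[1,T]$ at which $X$ is crowded, maximal with this property. Let $\bar I$ be the set of times in $[0,T]$ within distance one of $I$. Let $\cE(I)$ be the set of cells on the top level of $X^-$ which are empty at some time of $I$.

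\smallskip\noindent\textbf{Claim.} \emph{The following hold.
\begin{enumerate}[label=(\alph*),nosep]
\item Every cell of $\cE(I)$ is $X^-$-spanned at every time of $\bar I$.
\item For all $t,t'\in\bar I$ we have $[\omega_t\cap X]\subset[(\omega_{t'}\cap X)\cup\bigcup\cE(I)]$.
\item There is a time in $\bar I$ at which $X$ is not crowded.
\end{enumerate}}

\smallskip\noindent\emph{Proof of the Claim.}
Suppose that $Y\in\cE(I)$ is not $X^-$-spanned at some time of $\bar I$. The path from that time to a time of $I$ at which $Y$ is empty is a subcrossing of depth $m$ during which $X$ is crowded. We excluded this, so (a) holds.

Every step between two times of $\bar I$ has an endpoint in $I$. A flip in $X$ at such a step is therefore allowed by an empty cell which lies in $X$ or belongs to $\cE(I)$. Induction along the path from $t'$ to $t$ gives (b).

If (c) fails, then $I=[1,T]$ by maximality, and $\bar I=[0,T]$. By (a) and (b), $\omega_t\cap X\subset[\omega_0\cap(X\cup X^-)]$ for all $t$. Flips above $X$ use only cells in or above $X$. So, by induction on $t$, we get $\omega_t\cap S\subset[\omega_0\cap(S\cup S'\cup S'')]$. For $t=T$ this contradicts the definition of a crossing. The Claim is proved.

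\smallskip
Let $t_*\ge1$ be a time at which the $S$-active lanes are not $3M$-sparse. By \eqref{eq:active}, $S$ is crowded at time $t_*$. Let $I\ni t_*$ be the corresponding maximal interval for $X=S$. Apply Lemma~\ref{lem:closure} at the time given by (c), and use (b) with $t=t_*$. It follows that
\begin{equation}\label{eq:first}
\text{the lanes of $\cE(I)$ are not $2M$-sparse.}
\end{equation}
By (a) these lanes are $S'$-active throughout $I$. So $S'$ is crowded throughout $I$, by \eqref{eq:active}.

Let $I'\supset I$ be the corresponding maximal interval for $X=S'$, and let $t'\in\bar I'$ be a time at which $S'$ is not crowded. The $S'$-active lanes at time $t_*$ are not $2M$-sparse. By (b) and Lemma~\ref{lem:closure} at time $t'$, the lanes of $\cE(I')$ are therefore not $M$-sparse. By (a) and \eqref{eq:active}, $S''$ is crowded throughout $\bar I'$.

At time $t'$ the $S'$-active lanes are $M$-sparse. So, by \eqref{eq:first}, some $Y\in\cE(I)$ is not $S'$-spanned at time $t'$. The path from $t'$ to a time of $I$ at which $Y$ is empty is a subcrossing of depth $m$ to $Y$. It stays in $\bar I'$, so $S''$ is crowded during it. This contradicts our assumption.
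\end{proof}

\subsection{Proof of Proposition~\ref{prop:barrier}}

\begin{lem}\label{lem:rec}
For all $n\ge m\ge1$,
\[b(2n+2m)\le Cn\rho\,b(n)+Cn^{M+2}\rho^M\,b(m).\]
\end{lem}
\begin{proof}
Consider a crossing of depth $2n+2m$ to $Z$, and intersect all its configurations with $K(Z)$. By Observation~\ref{obs:cone}, the result is still a crossing, and its weak cells in $S(Z,2n+2m)$ lie within distance $Cn$ of $Z$. Apply Lemma~\ref{lem:quiet} or Lemma~\ref{lem:loud} to it. The resulting subcrossing visits its own barrier at a time other than its initial one. So, at some time $t\ge1$, the restricted crossing visits one of the following increasing events.
\begin{itemize}
\item $\cB(Y,n)\cap\{W\text{ is weak}\}$, where $(Y,W)$ is one of the $O(n)$ pairs of cells allowed by Lemma~\ref{lem:quiet}. In each of the three alternatives, $W$ lies outside $S(Y,n)$.
\item $\cB(Y,m)\cap\{X\text{ contains a crowd within distance $Cn$ of }Z\}$, where $Y$ is one of $O(n)$ cells on the top level of $S'$ or $S''$, and $X\in\{S,S',S''\}$ is disjoint from $S(Y,m)$.
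\end{itemize}
In each intersection the two events are independent. By \eqref{eq:crowd}, the probability of the union $\cB$ of all these events is at most the claimed bound. The event $\{\omega:\omega\cap K(Z)\in\cB\}$ is a barrier for $(Z,2n+2m)$, and it is contained in $\cB$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:barrier}]
Set $n_j=1$ for $-r\le j\le0$, and $n_{j+1}=2n_j+2n_{j-r}$ for $j\ge0$. Since $\gamma\ge2+2\gamma^{-r}$, we have $n_j\le\gamma^{j+r}$. Take $C\ge1$ as in Lemma~\ref{lem:rec}, and define
\[b_j=\prod_{0\le i<j}\big(2C\gamma^{i+r}\rho\big),\]
so that $b_j=1$ for $j\le0$. We claim that $b(n_j)\le b_j$ as long as $n_j\le\rho^{-(1-\delta/2)}$.

This is clear for $j\le0$. For the step from $j$ to $j+1$, apply Lemma~\ref{lem:rec} with $n=n_j$ and $m=n_{j-r}$. The first term is at most $b_{j+1}/2$. By \eqref{eq:constants}, the second is at most
\[C\rho^{\delta M/2-2}\,b_{j-r}\le\tfrac12\rho^{r+1}b_{j-r}\le\tfrac12b_{j+1},\]
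because $b_{j+1}/b_{j-r}$ is a product of at most $r+1$ factors, each at least $\rho$. This proves the claim.

Now take $j=\lfloor ak\theta/\log_2\gamma\rfloor-r$. Then $n_j\le q^{-ak}\le\rho^{-(1-\delta/2)}$. As $b$ is nonincreasing,
\begin{align*}
\log_2b(\lfloor q^{-ak}\rfloor)&\le-j(k-7M)\theta+\frac{j^2}2\log_2\gamma+O(\theta)\\
&=-\frac{k^2\theta^2}{\log_2\gamma}\Big(a-\frac{a^2}2-\frac{7Ma}k\Big)+O(\theta).
\end{align*}
By \eqref{eq:constants}, this is at most $-(a-a^2/2-\delta/2)k^2\theta^2+O(\theta)$.
\end{proof}

\section{From barriers to the tracer}\label{sec:tracer}

Section~\ref{sec:cage} gives an upper bound on $D$ for an arbitrary update family. Section~\ref{sec:sticks} gives the lower bound on $D$ for $\cU_k$. The theorems are deduced in Sections~\ref{sec:mainproof} and~\ref{sec:otherproofs}.

\subsection{Trapping the tracer}\label{sec:cage}

Let $\cU$ be an update family on $\Z^d$ with $\trel<\infty$. Write $\Lambda_R=[-R,R]^d\cap\Z^d$, and let $R$ be an integer such that $\Lambda_R$ contains all rules. Paths of sites are nearest-neighbour paths.

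\begin{defn}[Bottleneck]
A \emph{bottleneck of range $R$} is a pair $(\cG,\cB)$ of events depending only on $\Lambda_R$ such that every legal path from $\cG$ to $\{0\in\omega\}$ visits $\cB$. A site $x$ is \emph{loose} if $\sigma_x\omega\notin\cG$. We denote by $\pi$ the probability that a path of loose sites joins $\Lambda_R$ to the complement of $\Lambda_{2R}$.
\end{defn}

\begin{prop}\label{prop:cage}
There are $c,C>0$, depending only on $d$, such that every bottleneck of range $R$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $\mu(\cG)\ge3/4$ and $\mu(\cB)\le1/8$, then $\E(\tau_0)\ge c/(R^d\mu(\cB))$.
\item If $\pi+R^d\mu(\cB)\le c$, then $D\le CR^{2d+2}\mu(\cB)$.
\end{enumerate}
\end{prop}

Part (i) is standard. The test function for (ii) is the rightmost point of a trap. This idea appears in \cite{Blondel} in one dimension, and in \cite{ES} for the Kob--Andersen model.

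\begin{proof}
(i) By stationarity, the process visits $\cB$ by time $t$ with probability at most $(1+t|\Lambda_R|)\mu(\cB)$. For $t=1/(8|\Lambda_R|\mu(\cB))$ this is at most $1/4$. Hence $\tau_0>t$ with probability at least $1/2$.

(ii) Let $\cW$ be the set of $\omega$ such that $\omega\cup(\Z^d\setminus\Lambda_R)$ can be reached from $\cG$ by a legal path avoiding $\cB$. This event depends only on $\Lambda_R$, and
\[\cG\setminus\cB\subset\cW\subset\{0\notin\omega\}.\]
If $\omega\in\cW$ and $c_x(\omega)=1$, then $\omega^x\in\cW\cup\cB$. Hence $c_x\Var_x\1_\cW\le\mu_x(\cB)$, and
\begin{equation}\label{eq:wall}
\cD(\1_\cW)\le|\Lambda_R|\mu(\cB).
\end{equation}
Call $x$ \emph{free} if $\sigma_x\omega\notin\cW$. Every empty site is free. Every free site $x$ is loose or has $\sigma_x\omega\in\cB$.

\emph{Free components are small.} Call $z\in\Z^d$ \emph{bad} if a free path joins $Rz+\Lambda_R$ to the complement of $Rz+\Lambda_{2R}$. This event depends only on $Rz+\Lambda_{4R}$ and has probability at most $\pi+|\Lambda_{2R+1}|\mu(\cB)$. Consider a free path of $\ell^\infty$-diameter greater than $jR$, where $j\ge4$. The $z$ for which $Rz+\Lambda_R$ meets it are all bad, and they form a connected set with at least $j-2$ elements. If $c$ is small, the Peierls argument shows that connected bad sets have exponential tails.

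Let $H$ be the least integer $h\ge3R+1$ such that $\Lambda_h$ contains every free path which starts in $\Lambda_{3R+1}$ and avoids $\Lambda_{3R}$. By the above,
\begin{equation}\label{eq:tail}
\mu(H>jR)\le Ce^{-j}\qquad(j\ge1).
\end{equation}
The variable $H$ does not depend on the sites of $\Lambda_{2R}$. Every connected set of free sites meeting $\Lambda_{3R}$ lies in $\Lambda_H$. Write $H_y=H\circ\sigma_y$.

\emph{The test function.} If the origin is free, let $f_N(\omega)$ be the largest value of $x_i$ on its component in the set of free sites of $\Lambda_N$. Otherwise let $f_N(\omega)=0$. This function is local.

Suppose that $0$ and its neighbour $e$ are empty and that $H<N$. Then $0$ and $e$ lie in the same free component, which is contained in $\Lambda_{N-1}$. Thus $\langle e,e_i\rangle+f_N(\sigma_e\omega)-f_N(\omega)=0$. Since $0\le f_N\le N$, \eqref{eq:tail} shows that the second term of $\cF_i(f_N)$ in \eqref{eq:var} tends to $0$ as $N\to\infty$.

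It remains to bound $\cD(f_N)$. Let $A_y$ be the event that flipping $y$ changes the set of free sites. Only sites of $y+\Lambda_R$ can be affected, so $c_y\1_{A_y}$ depends only on $y+\Lambda_{2R}$ and is independent of $H_y$. By a union bound and translation invariance,
\[q(1-q)\mu(c_y\1_{A_y})\le\cD(\1_\cW).\]
Suppose that $f_N(\omega)\ne f_N(\omega^y)$. Then $A_y$ occurs, and the component of the origin meets $y+\Lambda_R$ in at least one of the two configurations. The component in the other configuration either meets $y+\Lambda_R$ too, or is contained in the first one. So both lie in $y+\Lambda_{H_y}$. It follows that $\|y\|_\infty\le H_y$ and $|f_N(\omega)-f_N(\omega^y)|\le2H_y$. Therefore, by \eqref{eq:tail},
\[\cD(f_N)\le\cD(\1_\cW)\sum_y\mu\big(4H^2\1_{\{H\ge\|y\|_\infty\}}\big)\le CR^{d+2}\,\cD(\1_\cW).\]
Now use \eqref{eq:wall} and let $N\to\infty$ in \eqref{eq:var}.
\end{proof}

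\subsection{Moving the tracer along sticks}\label{sec:sticks}

We compare the tracer with a static resistor network. Similar comparisons are used for lattice gases in \cite{Spohn,BT18}. The final step, which bounds a conductivity by disjoint crossings, is classical \cite{CC}.

\begin{prop}\label{prop:fast}
For $\cU_k$, as $q\to0$,
\[\log_2\trel\le\big(\tfrac12+o(1)\big)k^2\theta^2,\qquad\log_2(1/D)\le\big(\tfrac38+o(1)\big)k^2\theta^2.\]
\end{prop}
\begin{proof}
Put $p=q^k$. The cells of a lane are disjoint, and each site of a cell may be flipped when the previous cell is empty. Also, the variance over a cell is at most the sum of the mean variances over its sites. So the Poincar\'e inequality for the block East model gives
\[\mu(\Var_Vf)\le p^{-1}\te(\infty,p)\sum_{x\in V}\mu(c_x\Var_xf)\]
whenever $V$ is the set of sites of a lane. The lanes of type $1$ cover each site $k$ times. By the Efron--Stein inequality, $\trel\le kp^{-1}\te(\infty,p)$. With \eqref{eq:eastd} for $d=1$, this proves the first bound.

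Let $L=\lceil\theta p^{-1/2}\rceil$ and $\ell=4L$. The \emph{stick} of a cell $Z$ of type $i$ is $V(Z)=\bigcup_{j=1}^\ell(Z+je_i)$. As above, every local $g$ satisfies
\begin{equation}\label{eq:stick}
\mu\big(\1_{\{Z\subset\omega\}}\Var_{V(Z)}g\big)\le p^{-1}\te(\ell,p)\,\cD(g).
\end{equation}
Call the edge $\{x,x+e_i\}$ \emph{open} if it lies in the stick of an empty cell of type $i$.

Fix a local $f$. Set $\varphi(x)=x_1+f(\sigma_x\omega)$ and $g_i=\varphi(e_i)-\varphi(0)$, so that $\cD(g_i)\le4\cD(f)$. There are at most $k\ell$ cells $Z$ of type $i$ whose stick $V$ contains $0$ and $e_i$. For each of them, \eqref{eq:pin} gives
\[\mu_V(g_i^2)\le3q^{-2}\big(\mu_V(\1_{\{0,e_i\in\omega\}}g_i^2)+\Var_Vg_i\big).\]
Multiply by $\1_{\{Z\subset\omega\}}$, integrate, use \eqref{eq:stick}, and sum over $Z$ and $i$. We get
\begin{equation}\label{eq:compare}
\Sigma:=\sum_{i=1}^2\mu\big(\1_{\{\{0,e_i\}\text{ open}\}}\,g_i^2\big)\le C\ell q^{-2}p^{-1}\te(\ell,p)\,\cF_1(f).
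\end{equation}

We now bound $\Sigma$ from below. For $z\in\Z^2$ let $Q_z=Lz+[0,L)^2$. Call $z$ \emph{good} if, for each $i\in\{1,2\}$, an empty cell of type $i$ meets $Q_{z-2e_i}$. At least $cL^2$ disjoint cells of each type meet a given box. So $z$ is good with probability at least $1-2(1-p)^{cL^2}$, which tends to $1$. The range of dependence of these events, measured in $z$, is bounded.

If $z$ is good, then for each $i$ a straight open segment in direction $e_i$ traverses $Q_{z-e_i}\cup Q_z\cup Q_{z+e_i}$. The two segments of $z$ cross in $Q_z$. If $z\pm e_i$ is also good, then the segment of $z$ in direction $e_i$ crosses the perpendicular segment of $z\pm e_i$ in $Q_{z\pm e_i}$. Hence a path of good sites yields an open path which visits the corresponding boxes and stays inside their union.

By \cite{LSS}, the good sites dominate a supercritical Bernoulli site percolation of fixed parameter. By \cite[Theorem~11.1]{Kesten}, for large $N$ the square $[0,N)^2$ then has at least $cN$ disjoint good left-right crossings with probability at least $1/2$. On this event $[0,NL)^2$ contains $cN$ disjoint open paths. Since $f$ is bounded, $\varphi$ changes by at least $NL/2$ along each of them when $N$ is large. Their lengths $l_j$ add up to at most $(NL)^2$. Applying the Cauchy--Schwarz inequality twice,
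\[\sum_{\text{open }\{x,y\}\subset[0,NL)^2}(\varphi(x)-\varphi(y))^2\ge\sum_j\frac{(NL/2)^2}{l_j}\ge\frac{(cN)^2}4 .\]
The expectation of the left-hand side is at most $(NL)^2\Sigma$. So $\Sigma\ge c/L^2$, uniformly in $f$.

By \eqref{eq:var} and \eqref{eq:compare}, $D\ge q^C/\te(\ell,p)$. Finally, apply \eqref{eq:east1} with $\theta_p=k\theta$ and $n=\lceil\log_2\ell\rceil=k\theta/2+O(\log\theta)$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}\label{sec:mainproof}

Take the constants of \eqref{eq:constants}. Let $a\in(0,1-\delta]$ and $n=\lfloor q^{-ak}\rfloor$. Let $Y_1,\dots,Y_{2k}$ be the cells whose successor contains the origin. Define
\[\cG=\{0\notin\omega,\text{ and no }Y_j\text{ is }S(Y_j,n)\text{-spanned}\},\qquad\cB=\bigcup_j\cB(Y_j,n).\]
A legal path which starts in $\cG$ and empties the origin begins with a crossing of depth $n$ to some $Y_j$. So $(\cG,\cB)$ is a bottleneck of range $R=Cn$. By Proposition~\ref{prop:barrier},
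\begin{equation}\label{eq:muB}
\mu(\cB)\le2k\cdot2^{-(a-a^2/2-\delta)k^2\theta^2}.
\end{equation}

\paragraph{The lower bound on $\tau$}
Take $a=1-\delta$. Suppose that $Y_j$ is $S(Y_j,n)$-spanned, and apply Lemma~\ref{lem:closure} to $\omega\cap K(Y_j)$ with $\cE=\varnothing$. Either there is a crowd within distance $Cn$ of the origin, or the lane of $Y_j$ has a weak cell in $S(Y_j,n)$. Since $n\le\rho^{-(1-\delta/2)}$, \eqref{eq:constants} and \eqref{eq:crowd} give
\[1-\mu(\cG)\le q+Cn^{M+1}\rho^M+Cn\rho=o(1).\]
By Proposition~\ref{prop:cage}(i), \eqref{eq:muB} and \eqref{eq:tautrel}, both choices of $\tau$ satisfy $\log_2\tau\ge(1/2-2\delta)k^2\theta^2$.

\paragraph{The upper bound on $D$}
Take $a=1/2-\delta$. Then $R^2q^k\to0$, so with probability $1-o(1)$ no empty cell meets $\Lambda_{4R}$. A spanned cell which is not empty has a spanned parent. Hence, on this event, every loose site of $\Lambda_{2R+1}$ is empty. A path of $R$ empty sites starts in $\Lambda_R$ with probability at most $|\Lambda_R|(4q)^R=o(1)$. Thus $\pi=o(1)$. Proposition~\ref{prop:cage}(ii) and \eqref{eq:muB} give $\log_2(1/D)\ge(3/8-2\delta)k^2\theta^2$.

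\medskip
The opposite bounds follow from Proposition~\ref{prop:fast} and \eqref{eq:tautrel}. Taking $\delta$ small in terms of $\varepsilon$ proves all three assertions of the theorem.\qed

\subsection{Proofs of Theorems~\ref{th:east} and~\ref{th:univ}}\label{sec:otherproofs}

The lower bounds on $D$ follow from \eqref{eq:lower} and known upper bounds on $\trel$. For the East model we use \eqref{eq:eastd}. For Theorem~\ref{th:univ} we use \cite[Theorems~1(b) and~2(a)]{MMT}, which give $\trel\le\exp(O((\log q)^2))$ in case (a) and $\trel\le\exp(q^{-2\alpha}|\log q|^{O(1)})$ in case (b). It remains to supply bottlenecks for Proposition~\ref{prop:cage}.

\paragraph{The East model}
A bottleneck with the right probability was constructed in \cite{CFM16}. We give a short derivation by halving. Let
\[\Delta(z,n)=\{y\in\Z^d:\ y_i\le z_i\text{ for all }i,\ \|z-y\|_1<2^n\}.\]

\begin{lem}\label{lem:east}
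Let $(\omega_0,\dots,\omega_T)$ be legal for the East model, with $\omega_0\cap\Delta(z,n)=\varnothing$ and $z\in\omega_T$. Then at some time $t\ge1$ there are distinct empty sites $y_0,\dots,y_n\in\Delta(z,n)$ with $\|y_j-y_0\|_\infty<2^j$ for all $j$.
\end{lem}
\begin{proof}
For $n=0$ take $y_0=z$. For $n\ge1$ let $s$ be the last time at which $\Delta(z,n-1)$ has no empty site. The next flip is allowed by a site $u\in\Delta(z,n)$ with $\|z-u\|_1=2^{n-1}$, which is empty at time $s+1$. The set $\Delta(u,n-1)$ lies in $\Delta(z,n)$ and is disjoint from $\Delta(z,n-1)$.

If $\Delta(u,n-1)$ has an empty site at every time in $(s,T]$, apply the induction hypothesis to $z$ and the path from $s$ to $T$, and take $y_n$ in $\Delta(u,n-1)$. Otherwise, pick a time in $(s,T]$ at which it has none. Apply the induction hypothesis to $u$ and the reversed path from that time to $s+1$, and take $y_n$ in $\Delta(z,n-1)$. In both cases $y_0,y_n\in\Delta(z,n)$, so $\|y_n-y_0\|_\infty<2^n$.
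\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:east}]
Let $n=\lfloor\theta/d-\sqrt\theta\rfloor$ and $R=2^n$. Let $\cG=\{\omega\cap\Delta(0,n)=\varnothing\}$, and let $\cB$ be the event in Lemma~\ref{lem:east} for $z=0$. These form a bottleneck of range $R$, and
\[\mu(\cB)\le q^{n+1}\,2^{dn}\prod_{j=1}^n2^{d(j+1)}=2^{-\theta^2/(2d)+O(\theta)}.\]
Since $qR^d\to0$, with probability $1-o(1)$ there is no empty site in $\Lambda_{4R}$. So $\pi\to0$ and $\mu(\cG)\to1$. Proposition~\ref{prop:cage} shows that $D$ and $1/\E(\tau_0)$ are at most $2^{-\theta^2/(2d)+O(\theta)}$. Together with \eqref{eq:tautrel}, \eqref{eq:eastd} and \eqref{eq:lower}, this proves the theorem.
\end{proof}

\paragraph{Supercritical rooted families}
The main theorem of Mar\^ech\'e~\cite{Mareche} provides $\kappa=\kappa(\cU)>0$ with the following property. For every $n$ and $R=\lfloor\kappa n2^n\rfloor$, a legal path which starts with $\Lambda_R$ fully occupied and empties the origin has, at some time, more than $n$ empty sites in $\Lambda_R$.

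\begin{proof}[Proof of Theorem~\ref{th:univ}(a)]
Take $n=\lfloor\theta/5\rfloor$, $\cG=\{\omega\cap\Lambda_R=\varnothing\}$ and $\cB=\{|\omega\cap\Lambda_R|>n\}$. Then $q|\Lambda_{4R}|\le q^{1/2}$, so $\pi\le q^{1/2}$ and $\mu(\cB)\le q^{n/2}$. Apply Proposition~\ref{prop:cage}(ii).
\end{proof}

\paragraph{Critical families}
Let $\cU$ be critical with infinitely many stable directions. Let $B$ be the Euclidean ball of radius $1/(4q^\alpha)$ around the origin, and let $r_\cU$ be the largest norm of an element of a rule. Call a set \emph{linked} if it is connected by steps of length at most $r_\cU$.

Section~6 of \cite{HMT} constructs, for $L=1/(C_5q^\alpha)$ with $C_5$ a large constant, three events $\Omega_\downarrow$, $\Omega_\uparrow$ and $\cB$. They are denoted there by $\Omega_\downarrow$, $\Omega_\uparrow^{2N}$ and $\cB(\lfloor L\rfloor+1)$. They depend only on $\Lambda_R$, for some $R=\Theta(e^L)$, and have the following properties.
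\begin{enumerate}[label=(H\arabic*)]
\item $\Omega_\downarrow\cap\Omega_\uparrow=\varnothing$, and every legal path from $\Omega_\downarrow$ to $\Omega_\uparrow$ visits $\cB$ \cite[Corollary~6.5]{HMT}.
\item $\mu(\cB)\le e^{-L^2}$ \cite[Corollary~6.2]{HMT}.
\item $1-\mu(\Omega_\downarrow)\le e^{-3L}$. Indeed, summing the last display in the proof of \cite[Lemma~6.1]{HMT} over the columns gives $O(e^{4L-C_4L/C_1^2})$, where $C_4$ is large compared with $C_1$.
\item If $B\cap[\omega\cap B]$ contains a linked set of diameter at least $1/(10q^\alpha)$, then $\omega\in\Omega_\uparrow$. Indeed, $B$ lies in the last column, and such a set yields a modified spanned droplet of size at least $L$, as in the proofs of \cite[Lemmas~6.3 and~6.8]{HMT}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{th:univ}(b)]
Let $\cG=\Omega_\downarrow\cap\{0\notin[\omega\cap B]\}$. Consider a legal path from $\cG$ which empties the origin, and its first step after which $0\in[\omega\cap B]$. This step changes $[\omega\cap B]$, so it empties a site $x$ within distance $r_\cU$ of the complement of $B$. Every other site newly added to the closure uses, in its rule, a site newly added before it. So $0$ and $x$ are linked in the new closure, and the new configuration is in $\Omega_\uparrow$ by (H4). By (H1), $(\cG,\cB)$ is a bottleneck of range $R$.

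By (H3), with probability $1-o(1)$ we have $\sigma_x\omega\in\Omega_\downarrow$ for all $x\in\Lambda_{2R}$. Assume this, and let $x\in\Lambda_{2R}$ be loose. Then $x\in[\omega\cap(x+B)]$. By (H1) and (H4), the linked component of $x$ in this closure has diameter less than $1/(10q^\alpha)$. The site $x$ belongs to the closure of the empty sites of that component. Hence $x\in[\omega\cap(x_0+B)]$ for every $x_0$ within distance $1/(8q^\alpha)$ of $x$.

Now suppose that a loose path starts at $x_0\in\Lambda_R$ and leaves $\Lambda_{2R}$. Its initial part, up to distance $1/(8q^\alpha)$ from $x_0$, is a linked subset of $[\omega\cap(x_0+B)]$. By (H4) we get $\sigma_{x_0}\omega\in\Omega_\uparrow$, a contradiction. Thus $\pi=o(1)$. Proposition~\ref{prop:cage}(ii) and (H2) give $D\le e^{-L^2+O(L)}$.
\end{proof}

\section{Open problems}\label{sec:open}

Theorem~\ref{th:main} locates the exponent of $\cU_k$ only up to an error which vanishes as $k\to\infty$. A stick of length $q^{-(k-1)}$ typically meets a cell with $k-1$ empty sites, which it can complete. We expect sticks to branch at this scale and then to fill the plane. This would replace the constant $k^2/2$ for $\tau$ by $(k^2-1)/2$.

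\begin{conj}\label{conj}
For the family $\cU_k$ with $k\ge3$,
\[\lim_{q\to0}\frac{\log(1/D)}{\log\tau}=\frac{3k^2}{4(k^2-1)}.\]
\end{conj}

It is natural to ask which exponents occur for supercritical rooted families, and in particular whether they are bounded away from $0$. For critical families, Theorem~\ref{th:univ}(b) shows that $1/D$ and $\tau$ have the same critical exponent, but it does not identify the ratio of their logarithms. We do not know whether a critical KCM can satisfy a fractional Stokes--Einstein relation.

\end{document}
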